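\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\numberwithin{equation}{section}

\newtheorem*{theoremU}{Theorem \ref{uniform}}
\newtheorem*{theoremS}{Theorem \ref{sharp}}
\newtheorem*{theoremG}{Theorem \ref{generalizedGolod}}
\newtheorem*{theoremE}{Theorem \ref{counterexample}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\syz}{syz}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\curv}{curv}

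\newcommand{\fm}{\mathfrak m}
\newcommand{\bN}{\mathbb N}
\newcommand{\bn}{\mathbf n}
\newcommand{\rh}{\mathrm h}
\newcommand{\rH}{\mathrm H}

\begin{document}

\title[Finite complexity and syzygies of the residue field]{On modules of finite complexity and syzygies of the residue field of a local ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a module of finite complexity over a Noetherian local ring has complexity at most the codepth of the ring. This solves a problem of Avramov. The bound drops by two if the ring is not a complete intersection, and by three if it is moreover Gorenstein. We also bound the complexity in terms of the multiplicity and the Loewy length. All these bounds are sharp. In the second part we answer two questions of Cuong and Kobayashi. In particular, if a syzygy of the residue field is a direct summand of a sum of lower syzygies, then the ring is generalized Golod, but it need not be Golod.
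\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a finitely generated module over a Noetherian local ring $(R,\fm,k)$, with Betti numbers $\beta_n(M)$ and syzygies $\syz_n^R(M)$. We write $e$ for the embedding dimension of $R$ and $c=e-\depth R$ for its codepth. The growth of the Betti sequence is measured on the polynomial and exponential scales by the \emph{complexity} and the \emph{curvature}:
\[
\cx M=\inf\{d\in\bN\mid \beta_n(M)=O(n^{d-1})\},\qquad \curv M=\limsup_{n}\sqrt[n]{\beta_n(M)}.
\]
A basic task is to find out how the singularity of $R$ restricts these numbers.

Over a complete intersection, Gulliksen \cite{Gul74} showed that $\cx M\le c$ for every $M$. Over any other ring one has $\curv k>1$ by a theorem of Avramov \cite[Corollary 8.2.2]{Avr98}, but modules of finite positive complexity may still exist. Avramov \cite[Problem 4.2.2]{Avr98} asked whether they obey Gulliksen's bound.

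\begin{problem}[Avramov]\label{Avramov}
Does $\cx M<\infty$ imply $\cx M\le c$?
\end{problem}

Avramov-Gasharov-Peeva \cite{AGP97} gave a positive answer for modules of finite complete intersection dimension, using cohomology operators. Avramov \cite{Avr89} treated rings of codepth at most three and Gorenstein rings of codepth four, using the rationality of Poincar\'e series. Neither tool is available in general. As Bergh \cite{Ber} points out, it was not even clear that the finite complexities over a fixed ring are bounded. For recent progress on other growth problems from \cite{Avr98}, see Kimura \cite{Kim26}.

Cuong-Kobayashi \cite{CK25} approach Betti growth through direct summands of the syzygies of $k$. When one such syzygy is a summand of another, they obtain periodic monotonicity of Betti sequences and the Tachikawa conjecture. They also prove the converse of a theorem of Cuong-Dao-Eisenbud-Kobayashi-Polini-Ulrich \cite{CDEKPU25}. To state the combined result, let $K$ be the Koszul complex on a minimal generating set of $\fm$, and put $\rh_i(M)=\dim_k\rH_i(M\otimes_RK)$ and $\rh(M)=\sum_i\rh_i(M)$. Then $R$ is Golod exactly when
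\begin{equation}\label{GolodDecomposition}
\syz_n^R(k)\simeq\bigoplus_{j=1}^c\syz_{n-j-1}^R(k)^{\oplus\rh_j(R)}
\end{equation}
holds for $n=e+1$.

This paper treats two problems. The first is Problem \ref{Avramov}, which we solve for all local rings. The estimate we obtain has a constant that depends only on $c$.

\begin{theoremU}
Let $R$ be a Noetherian local ring of codepth $c\geq1$, and let $M$ be a finitely generated $R$-module of finite complexity. Then
\[
\beta_n(M)\le (c+1)^{c^2}\,\rh(M)\,(n+1)^{c-1}\quad\text{for all }n\ge0.
\]
In particular, $\cx M\le c$.
\end{theoremU}

If $c=0$, then $R$ is regular and every module has complexity zero. Away from complete intersections we prove stronger bounds, each of which is attained for every $d\geq 1$.

\begin{theoremS}
Let $(R,\fm,k)$ be a Noetherian local ring of codepth $c$ which is not a complete intersection. Suppose some finitely generated $R$-module has complexity $d$, where $1\le d<\infty$.
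\begin{itemize}
\item[(a)] One has $d\le c-2$.
\item[(b)] If $R$ is Gorenstein, then $d\le c-3$.
\item[(c)] If $R$ is Artinian, then $\fm^{d+1}\ne0$.
\item[(d)] If $R$ is Cohen-Macaulay, then its multiplicity is at least $2^d(1+\curv k)$.
\end{itemize}
\end{theoremS}

The proofs build on an idea of Gerko \cite{Ger04}, who showed that $\fm^r\neq0$ whenever an Artinian ring has $r$ non-free modules that are strongly Tor-independent. Altmann and Sather-Wagstaff \cite{AS} bounded the size of such families by the codepth. We assume no vanishing of $\Tor$. Instead we show by counting that a suitable high syzygy of a module of complexity $d$, taken $d$ times, is close enough to being Tor-independent for their argument to apply.

The second problem comes from the two questions that end \cite{CK25}. Is $R$ Golod if \eqref{GolodDecomposition} holds for some $n>e+1$? Is $R$ Golod if, for some $n>e$, the module $\syz_n^R(k)$ is a direct summand of a finite direct sum of modules $\syz_i^R(k)$ with $i\le n-2$? The first answer is yes (Proposition \ref{eventual}). The second is no, although a weaker conclusion holds. Here $\pi^*(R)$ is the homotopy Lie algebra of $R$.

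\begin{theoremG}
Let $n\geq 1$. Suppose $\syz_n^R(k)$ is a direct summand of a finite direct sum of modules $\syz_i^R(k)$ with $i<n$. Then $\pi^{\ge n}(R)$ is a free graded Lie algebra, so $R$ is a generalized Golod ring.
\end{theoremG}

\begin{theoremE}
Over every field $k$ of characteristic different from $2$ there is an Artinian local algebra $R$ of embedding dimension $4$ which is not Golod and satisfies
\[
\syz_n^R(k)\simeq\bigoplus_{j=1}^7\syz_{n-j-1}^R(k)^{\oplus w_j}\quad\text{for all }n\ge9,
\]
where $(w_1,\dots,w_7)=(23,56,48,35,56,48,13)$.
\end{theoremE}

We do not settle the general Tachikawa conjecture. Section 2 contains the proofs of Theorems \ref{uniform} and \ref{sharp}, with examples and an application to Bass numbers. Section 3, which is independent of Section 2, deals with the questions on Golod rings.

\section{Tensor products of truncated resolutions, Betti growth and complexity}

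We keep the notation of the introduction. Modules are finitely generated unless stated otherwise, unadorned tensor products are over $R$, and $\ell$ denotes length. Recall that $\rH_i(K)=0$ for $i>c$.

In this section $A$ stands either for the Koszul complex $K$ or, when $R$ is Artinian, for $R$ itself. We put
\[
\rh_i(M)=\ell(\rH_i(M\otimes A)),\qquad \rh(M)=\sum_i\rh_i(M).
\]
In both cases these numbers are finite, and $\rh_i(M)=0$ unless $0\le i\le e$. We take $A=K$ except where the other choice is mentioned.

Let $M_1,\dots,M_r$ be modules with minimal free resolutions $(F^1,\partial^1),\dots,(F^r,\partial^r)$, where $\partial^i_0=0$. Let $\bn=(n_1,\dots,n_r)\in\bN^r$ and $N=n_1+\dots+n_r$. Using brutal truncations, set
\[
X^i=F^i/F^i_{<n_i},\qquad Y^i=\Sigma(F^i_{<n_i}).
\]
Let $\delta^i\colon X^i\to Y^i$ be the morphism of complexes which is $\partial^i_{n_i}$ in degree $n_i$ and zero elsewhere. Up to sign, it induces the connecting homomorphism of the degreewise split exact sequence
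\begin{equation}\label{truncation}
0\longrightarrow F^i_{<n_i}\longrightarrow F^i\longrightarrow X^i\longrightarrow0,
\end{equation}
and of its tensor product with any complex. Put $X=X^1\otimes\dots\otimes X^r$ and $Y=Y^1\otimes\dots\otimes Y^r$. We study the map
\[
\Delta(\bn)=\rH_N(\delta^1\otimes\dots\otimes\delta^r\otimes A)\colon\ \rH_N(X\otimes A)\longrightarrow\rH_N(Y\otimes A).
\]

For an integer $z\ge0$, define
\begin{equation}\label{error}
S_z(\bn)=\sum_{j=1}^r\sum_{x}\rh_{N-z-|x|-(r-j)}(M_j)\prod_{i\ne j}\beta_{x_i}(M_i).
\end{equation}
Here $x=(x_i)_{i\ne j}$ runs over the tuples of integers with $x_i\ge n_i$ for $i<j$ and $0\le x_i<n_i$ for $i>j$, and $|x|=\sum_{i\neq j}x_i$. Only tuples with $|x|\le N-z$ contribute.

Our first lemma bounds the image of $\Delta(\bn)$ from below.

\begin{lemma}\label{counting}
For either choice of $A$, one has
\[
\ell(\Ima\Delta(\bn))\ge\prod_{i=1}^r\beta_{n_i}(M_i)-S_0(\bn).
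\]
\end{lemma}

\begin{proof}
The complex $X$ starts in degree $N$, so
\[
\rH_N(X\otimes A)\cong\syz^R_{n_1}(M_1)\otimes\dots\otimes\syz^R_{n_r}(M_r)\otimes\rH_0(A).
\]
This module has length at least $\prod_i\beta_{n_i}(M_i)$. It remains to show that the kernel of $\Delta(\bn)$ has length at most $S_0(\bn)$.

Factor $\Delta(\bn)$ by applying first $\delta^r$, then $\delta^{r-1}$, and so on. After a permutation of tensor factors, the step that applies $\delta^j$ is $\rH_N(\delta^j\otimes A\otimes D^j)$, where
\[
D^j=X^1\otimes\dots\otimes X^{j-1}\otimes Y^{j+1}\otimes\dots\otimes Y^r.
\]
By \eqref{truncation}, the kernel of this step is a quotient of $\rH_N(F^j\otimes A\otimes D^j)$. The complex $D^j$ is non-negatively graded and consists of finite free modules, and $F^j\otimes A$ is quasi-isomorphic to $M_j\otimes A$. Filtering $D^j$ by its brutal truncations gives
\[
\ell(\rH_N(F^j\otimes A\otimes D^j))\le\sum_{s}\rh_{N-s}(M_j)\operatorname{rank}D^j_s.
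\]
The right-hand side is the $j$-th summand of $S_0(\bn)$. The length of the kernel of a composite is at most the sum of the lengths of the kernels of its factors, and the lemma follows.
\end{proof}

The second lemma says that $\Delta(\bn)$ vanishes when there are too many factors. It uses Wiebe's theorem: if the zeroth Fitting ideal of the maximal ideal of a Noetherian local ring is non-zero, then the ring is an Artinian complete intersection (see \cite{Wie69} or \cite[Theorem 2.3.16]{BH98}).

\begin{lemma}\label{vanishing}
Let $A=K$. Then $\Delta(\bn)=0$ if $r>c$. If $R$ is not a complete intersection, then $\Delta(\bn)=0$ also for $r=c$.
\end{lemma}

\begin{proof}
Write $Z_i$ and $B_i$ for the cycles and boundaries of $K$, and consider the subcomplexes
\[
J=Z_1\oplus K_{\ge2},\qquad I=B_c\oplus K_{>c}.
\]
The map $K/J\to k$ is a quasi-isomorphism, and $I$ has zero homology.

We claim that $J^r\subseteq I$. For $r>c$ this holds for degree reasons. For $r=c$ we need $Z_1^c\subseteq B_c$, that is, $\rH_1(K)^c=0$. Factoring out a regular element of $\fm\setminus\fm^2$ changes neither $c$, nor the algebra $\rH(K)$, nor the complete intersection property. So to check this we may assume $\depth R=0$ and $c=e$. Then $\rH_1(K)^e\subseteq K_e\cong R$ is the ideal of $e\times e$ minors of a presentation matrix of $\fm$. It is zero by Wiebe's theorem, which proves the claim.

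The multiplication of $K$ induces products
\[
\rH(C\otimes K)\otimes\rH(C'\otimes K)\longrightarrow\rH(C\otimes C'\otimes K),
\]
natural in the complexes $C$ and $C'$. The module $\rH_N(X\otimes K)$ is generated by the products of the classes $[v_i\otimes1]$ with $v_i\in F^i_{n_i}$. Hence $\Ima\Delta(\bn)$ is generated by the products of the classes
\[
\xi_i=[\delta^i(v_i)\otimes1]\in\rH(Y^i\otimes K).
\]
Since $F^i$ is minimal, $\xi_i$ maps to zero in $\rH(Y^i\otimes K/J)\cong Y^i\otimes k$. So it is represented by a cycle in $Y^i\otimes J$. The product $\xi_1\cdots\xi_r$ is then represented by a cycle in $Y\otimes J^r\subseteq Y\otimes I$. The last complex has zero homology, because $Y$ is a bounded complex of free modules.
\end{proof}

The two lemmas give non-linear inequalities between Betti numbers. The next lemma converts them into growth estimates.

\begin{lemma}\label{numerical}
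Let $b\colon\bN\to[0,\infty)$ be bounded above by a polynomial. Let $r,q\ge2$ be integers and let $C>0$. Suppose that
\[
b(n)^r\le C(n+1)^{r-2}\,b(qn)^{r-1}\quad\text{for all }n\ge1.
\]
Then $b(n)\le Cq^{(r-1)(r-2)}(n+1)^{r-2}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Put $g(n)=b(n)/\bigl(Cq^{(r-1)(r-2)}(n+1)^{r-2}\bigr)$. Since $qn+1\le q(n+1)$, the hypothesis gives $g(n)^r\le g(qn)^{r-1}$. If $g(n)>1$ for some $n\geq 1$, then
\[
\log g(q^sn)\ge\Bigl(\frac r{r-1}\Bigr)^s\log g(n)\quad\text{for all }s\ge0.
\]
The right-hand side grows exponentially in $s$. The left-hand side is bounded above by a linear function of $s$, as $g$ is bounded by a polynomial. This is a contradiction.
\end{proof}

For a fixed module $M$ we write from now on
\[
b(n)=\max\{\beta_i(M)\mid0\le i\le n\}.
\]
We will repeatedly use that, for $t\geq 1$, at most $(s+1)^{t-1}$ elements of $\bN^t$ have a given sum not exceeding $s$. We can now solve Problem \ref{Avramov}.

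\begin{theorem}\label{uniform}
Let $R$ be a Noetherian local ring of codepth $c\geq1$, and let $M$ be a finitely generated $R$-module of finite complexity. Then
\[
\beta_n(M)\le (c+1)^{c^2}\,\rh(M)\,(n+1)^{c-1}\quad\text{for all }n\ge0.
\]
In particular, $\cx M\le c$.
\end{theorem}

\begin{proof}
We may assume $M\neq 0$, and also $n\ge1$ because $\beta_0(M)=\rh_0(M)$. Choose $m\le n$ with $\beta_m(M)=b(n)$. Take $r=c+1$, $M_1=\dots=M_r=M$ and $\bn=(m,\dots,m)$, so that $N\le rn$. By Lemmas \ref{counting} and \ref{vanishing},
\begin{align*}
b(n)^r\le S_0(\bn)&\le r\,\rh(M)\,(rn+1)^{r-2}\,b(rn)^{r-1}\\
&\le r^{r-1}\,\rh(M)\,(n+1)^{r-2}\,b(rn)^{r-1}.
\end{align*}
This holds for all $n\geq 1$. Lemma \ref{numerical} with $q=r$ gives $b(n)\le r^{(r-1)^2}\rh(M)(n+1)^{r-2}$, as required.
\end{proof}

We turn to rings that are not complete intersections. For these, the exponential growth of the resolution of $k$ lets us add one more tensor factor.

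Fix a real number $\lambda$ with $1<\lambda<\curv k$. Call an integer $p\ge1$ a \emph{peak} if
\begin{equation}\label{peak}
\beta_{p-y}(k)\le\lambda^{-y}\beta_p(k)\quad\text{for }0\le y\le p.
\end{equation}
The sequence $\lambda^{-n}\beta_n(k)$ is unbounded, so there are arbitrarily large peaks. Every peak satisfies $\beta_p(k)\ge\lambda^p$.

\begin{proposition}\label{smallError}
Suppose $R$ is not a complete intersection, and let $M$ have complexity $d$ with $1\le d<\infty$. Take $r=d+1$ and $(M_1,\dots,M_r)=(M,\dots,M,k)$. For either choice of $A$ and every $\varepsilon>0$, there are an integer $m\ge1$ with $\beta_{m-1}(M)\le\beta_m(M)$ and a peak $p$ such that
\[
\sum_{z\ge0}\lambda^{-z}S_z(\bn)\le\varepsilon\,\beta_m(M)^d\beta_p(k)
\]
for all $\bn\in\{m-1,m\}^d\times\{p-1,p\}$.
\end{proposition}

\begin{proof}
All Betti numbers of $M$ are positive, since $d\geq 1$. Put $\gamma=\sum_{z\ge0}\lambda^{-z}$. Write $S_z(\bn)=S'_z+S''_z$, where $S'_z$ collects the summands $j\le d$ of \eqref{error} and $S''_z$ is the summand $j=d+1$. We first choose $m$ so that, for every peak $p$,
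\begin{equation}\label{half}
\sum_{z\ge0}\lambda^{-z}S'_z\le\frac\varepsilon2\,\beta_m(M)^d\beta_p(k).
\end{equation}

Let $E(s)$ be the coefficient of $t^s$ in the series
\[
\Bigl(\sum_i\rh_i(M)t^i\Bigr)\Bigl(\sum_i\beta_i(M)t^i\Bigr)^{d-1}.
\]
In $S'_z$ write $x_{d+1}=p-y$, so that $p-n_{d+1}<y\le p$. Dropping the restrictions on the other $x_i$ and using \eqref{peak}, we get
\begin{equation}\label{firstTerms}
S'_z\le\beta_p(k)\sum_{j=1}^d\sum_y\lambda^{-y}E(s_{jyz}),
\end{equation}
where $s_{jyz}=N-z-(p-y)-(d+1-j)$.

Suppose $d=1$. Then $E(s)=\rh_s(M)$ and $s_{1yz}\ge m-1-z$. Hence $S'_z=0$ for $z<m-1-e$, and for $m>e$ we obtain
\[
\sum_{z\ge0}\lambda^{-z}S'_z\le\gamma^2\,\rh(M)\,\lambda^{-(m-1-e)}\beta_p(k).
\]
A sequence of positive integers cannot be eventually strictly decreasing, so there are arbitrarily large $m$ with $\beta_{m-1}(M)\le\beta_m(M)$. Any sufficiently large one satisfies \eqref{half}.

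Suppose $d\ge2$. For $s\geq 0$ we have $E(s)\le\Phi(s)$, where
\[
\Phi(s)=\rh(M)(s+1)^{d-2}b(s)^{d-1}
\]
is non-decreasing and bounded by a polynomial. Also $s_{jyz}\le dm+y$. Since $\cx M=d$, the function $b(l)$ is not $O(l^{d-2})$. By Lemma \ref{numerical}, the positive numbers
\[
\theta(l)=\frac{(l+1)^{d-2}\,b((d+1)l)^{d-1}}{b(l)^d}\qquad(l\geq 1)
\]
are not bounded away from zero. Thus $\liminf_{l\to\infty}\theta(l)=0$. Given $l$, choose $m\le l$ with $\beta_m(M)=b(l)$. As $b$ is unbounded, $m\ge1$ when $l$ is large, and then $\beta_{m-1}(M)\le\beta_m(M)$. Splitting the sum over $y$ in \eqref{firstTerms} at $y=l$ gives
\begin{align*}
\frac{1}{d\gamma\beta_p(k)}\sum_{z\ge0}\lambda^{-z}S'_z
&\le\gamma\,\Phi((d+1)l)+\sum_{y>l}\lambda^{-y}\Phi((d+1)y)\\
&\le\gamma\,\rh(M)(d+1)^{d-2}\,\theta(l)\,\beta_m(M)^d+\sum_{y>l}\lambda^{-y}\Phi((d+1)y).
\end{align*}
The last sum is the tail of a convergent series. So \eqref{half} holds when $l$ is large and $\theta(l)$ is small.

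Now $m$ is fixed. For every $z\geq 0$ we have
\[
S''_z\le\rh(k)\,(dm+p+1)^{d-1}\,b(dm+p)^d,
\]
which is bounded by a polynomial in $p$. Since $\beta_p(k)\ge\lambda^p$, every sufficiently large peak satisfies $\sum_z\lambda^{-z}S''_z\le\frac\varepsilon2\beta_p(k)$. Adding this to \eqref{half} completes the proof.
\end{proof}

We are ready to prove the sharp bounds.

\begin{theorem}\label{sharp}
Let $(R,\fm,k)$ be a Noetherian local ring of codepth $c$ which is not a complete intersection. Suppose some finitely generated $R$-module has complexity $d$, where $1\le d<\infty$.
\begin{itemize}
\item[(a)] One has $d\le c-2$.
\item[(b)] If $R$ is Gorenstein, then $d\le c-3$.
\item[(c)] If $R$ is Artinian, then $\fm^{d+1}\ne0$.
\item[(d)] If $R$ is Cohen-Macaulay, then its multiplicity is at least $2^d(1+\curv k)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $M$ be a module of complexity $d$.

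(a) Take $m$ and $p$ from Proposition \ref{smallError} with $A=K$ and $\varepsilon<1$, and let $\bn=(m,\dots,m,p)$. Lemma \ref{counting} shows that $\Delta(\bn)\ne0$. There are $d+1$ factors, so $d+1<c$ by Lemma \ref{vanishing}.

For the remaining parts we may assume that $R$ is Artinian. Indeed, let $R$ be Cohen-Macaulay. Passing to $R[X]_{\fm R[X]}$, we may assume $k$ is infinite. A minimal reduction of $\fm$ is then generated by a regular sequence $\underline a$ which is part of a minimal generating set of $\fm$. The length of $R/(\underline a)$ is the multiplicity of $R$. Passing to this quotient preserves the codepth, $\curv k$, and the Gorenstein and complete intersection properties. Finally, $\syz^R_{\dim R}(M)\otimes R/(\underline a)$ has complexity $d$ over $R/(\underline a)$.

(b) Take $m,p,\bn$ as in (a), so that $N=dm+p$. Choose a peak $p'\ge N$, and set
\[
q=p'+e+2,\qquad M_0=\Hom_R(\syz_q^R(k),R),\qquad n_0=e+1.
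\]
As $R$ is self-injective, dualizing the first $q$ terms of the minimal resolution of $k$ gives the first $q$ terms of the minimal resolution of $M_0$. Thus $\beta_i(M_0)=\beta_{q-1-i}(k)$ for $0\le i<q$, and \eqref{peak} yields
\[
\beta_{n_0+z}(M_0)\le\lambda^{-z}\beta_{n_0}(M_0)\quad\text{for }0\le z\le N.
\]

Consider the family $(M_0,M,\dots,M,k)$ and the tuple $\bn'=(n_0,\bn)$. In $S_0(\bn')$, the summand in which $M_j$ is $M_0$ involves only numbers $\rh_s(M_0)$ with $s\ge n_0>e$, so it vanishes. In the other summands write $x_0=n_0+z$. This gives
\[
S_0(\bn')=\sum_{z=0}^N\beta_{n_0+z}(M_0)\,S_z(\bn)\le\varepsilon\,\beta_{n_0}(M_0)\,\beta_m(M)^d\beta_p(k).
\]
By Lemma \ref{counting}, $\Delta(\bn')\ne0$. Now there are $d+2$ factors, so $d+2<c$.

(c) Take $A=R$. The complex $Y$ ends in degree $N$, so $\rH_N(Y)\subseteq Y_N$, and for every $\bn$ we have
\begin{equation}\label{image}
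\Ima\Delta(\bn)=\Ima(\partial^1_{n_1}\otimes\dots\otimes\partial^r_{n_r})\subseteq\fm^rY_N.
\end{equation}
As in (a), this module is non-zero for $r=d+1$ and a suitable $\bn$.

(d) Take $A=R$ and any $\varepsilon>0$. Let $m,p$ be given by Proposition \ref{smallError}, and write $(a_1,\dots,a_r)=(m,\dots,m,p)$. Consider the free module
\[
G=F^1_{a_1-1}\otimes\dots\otimes F^r_{a_r-1}.
\]
For $T\subseteq\{1,\dots,r\}$, let $G_T\subseteq G$ be the image of the map which is $\partial^i_{a_i}$ in the positions $i\in T$ and the identity elsewhere. Let $\phi_T$ be the map on $G$ which is the identity in the positions $i\in T$ and $\partial^i_{a_i-1}$ elsewhere. Then $\phi_T(G_{T'})=0$ unless $T'\subseteq T$. By \eqref{image}, $\phi_T(G_T)=\Ima\Delta(\bn_T)$, where $\bn_T$ has entries $a_i$ for $i\in T$ and $a_i-1$ otherwise.

List the subsets as $T_1,T_2,\dots$ in order of non-increasing cardinality. The map $\phi_{T_s}$ kills $G_{T_1}+\dots+G_{T_{s-1}}$, so adding $G_{T_s}$ to this sum increases its length by at least $\ell(\Ima\Delta(\bn_{T_s}))$. Lemma \ref{counting} and Proposition \ref{smallError} now give
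\[
\ell(R)\prod_{i=1}^r\beta_{a_i-1}(M_i)\ge\prod_{i=1}^r\bigl(\beta_{a_i-1}(M_i)+\beta_{a_i}(M_i)\bigr)-2^r\varepsilon\prod_{i=1}^r\beta_{a_i}(M_i).
\]
Divide by the first product on the right. Since $\beta_{m-1}(M)\le\beta_m(M)$ and $\lambda\beta_{p-1}(k)\le\beta_p(k)$, we obtain
\[
\frac{\ell(R)}{2^d(1+\lambda)}\ge1-2^{d+1}\varepsilon.
\]
It remains to let $\varepsilon\to0$ and then $\lambda\to\curv k$.
\end{proof}

\begin{example}\label{sharpness}
Let $B$ be an Artinian local $k$-algebra with residue field $k$, and set
\[
R=B[x_1,\dots,x_d]/(x_1^2,\dots,x_d^2).
\]
The module $R/(x_1,\dots,x_d)$ has Poincar\'e series $(1-t)^{-d}$, hence complexity $d$. For $B=k$ we have $d=c$.

Let $B=k[y_1,\dots,y_s]/(y_1,\dots,y_s)^2$ with $s\ge2$. Then $R$ is not a complete intersection, $\curv k=s$, $\ell(R)=2^d(1+s)$ and $\fm^{d+2}=0$. So parts (c) and (d) of Theorem \ref{sharp} are sharp, and $s=2$ gives equality in (a).

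Equality in (b) holds for the Gorenstein ring $B=k[u,v,w]/(uv,uw,vw,u^2-v^2,u^2-w^2)$.
\end{example}

The same bounds govern injective resolutions.

\begin{corollary}\label{Bass}
Suppose the Bass numbers $\mu^n(M)$ are bounded by a polynomial, and let $d\in\bN$ be least with $\mu^n(M)=O(n^{d-1})$. Then $d\le c$. If $d\ge1$ and $R$ is not a complete intersection, then $d$ satisfies all conclusions of Theorem \ref{sharp}.
\end{corollary}

\begin{proof}
Let $D$ be the Matlis dual of the complex $M\otimes K$. Its total homology has finite length, and
\[
\dim_k\Tor^R_n(k,D)=\dim_k\Ext_R^n(k,M\otimes K)=\sum_{i=0}^e\binom ei\mu^{n+i}(M).
\]
A sufficiently high truncation of the minimal free resolution of $D$ is, up to shift, the minimal free resolution of a finitely generated module. That module has complexity $d$.
\end{proof}

\section{Recursive syzygy decompositions and generalized Golod rings}

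In this section $\rh_i$ always refers to Koszul homology. We begin with the first question of Cuong and Kobayashi \cite[Question 3.11]{CK25}.

Put $\sigma(t)=\sum_{j\ge1}\rh_j(R)t^{j+1}$. A module $M$ is called \emph{Golod} if
\[
(1-\sigma(t))\sum_n\beta_n(M)t^n=\sum_i\rh_i(M)t^i.
\]
Levin \cite{Lev85} proved that a local ring with a non-zero Golod module is a Golod ring.

\begin{proposition}\label{eventual}
If \eqref{GolodDecomposition} holds for some $n\ge e+1$, then $R$ is Golod.
\end{proposition}

\begin{proof}
We may assume $R$ is not regular. Write $\Omega_n=\syz_n^R(k)$ and $\beta_n=\beta_n(k)$. Taking Betti numbers in \eqref{GolodDecomposition} gives $\beta_n=\sum_{j\ge1}\rh_j(R)\beta_{n-j-1}$ for all large $n$. The long exact sequences of Koszul homology give, as in \cite[Lemma 3.3]{CK25},
\[
\rh_0(\Omega_{n+1})\le\rh_1(\Omega_n),\qquad\rh_i(\Omega_{n+1})\le\beta_n\rh_i(R)+\rh_{i+1}(\Omega_n)\quad(i\ge1).
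\]
For $n>e$ these combine into the chain
\[
\beta_n=\rh_0(\Omega_n)\le\rh_1(\Omega_{n-1})\le\beta_{n-2}\rh_1(R)+\rh_2(\Omega_{n-2})\le\dots\le\sum_{j=1}^e\rh_j(R)\beta_{n-j-1}.
\]
So all of them are equalities for large $n$. In terms of $H_n(t)=\sum_i\rh_i(\Omega_n)t^i$, this says that $H_n=\beta_n(1-\sigma)+tH_{n+1}$. Iterating, we get $H_n=(1-\sigma)\sum_{i\ge0}\beta_{n+i}t^i$. Hence $\Omega_n$ is a non-zero Golod module for large $n$.
\end{proof}

Now we drop the condition on the multiplicities, as in \cite[Question 3.12]{CK25}. Recall that $\Ext_R(k,k)$ is the universal enveloping algebra of the graded Lie algebra $\pi^*(R)$; see \cite[Chapter 10]{Avr98}. The ring $R$ is \emph{generalized Golod} if $\pi^{\ge n}(R)$ is free for some $n$, which means that its enveloping algebra is a free associative algebra. Avramov \cite{Avr94} showed that over such a ring the Poincar\'e series of all finitely generated modules are rational, with a common denominator.

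The next proof lowers the degree of a relation, in the spirit of Cohn's weak algorithm \cite{Coh85}.

\begin{theorem}\label{generalizedGolod}
Let $n\geq 1$. Suppose $\syz_n^R(k)$ is a direct summand of a finite direct sum of modules $\syz_i^R(k)$ with $i<n$. Then $\pi^{\ge n}(R)$ is a free graded Lie algebra, so $R$ is a generalized Golod ring.
\end{theorem}

\begin{proof}
Put $U=\Ext_R(k,k)$. The iterated connecting homomorphism
\[
\Ext_R(\syz_i^R(k),k)\longrightarrow U^{\ge i}
\]
is bijective, left $U$-linear and of degree $i$. The hypothesis therefore provides left $U$-linear maps $U^{\ge n}\to U$, homogeneous of negative degrees, whose kernels intersect in zero.

Let $V\subseteq U$ be the enveloping algebra of $\pi^{\ge n}(R)$. Its augmentation ideal $V^+$ lies in $U^{\ge n}$. By the Poincar\'e-Birkhoff-Witt theorem, $U$ has a homogeneous basis as a left $V$-module. The coordinate maps $U\to V$ have non-positive degrees. Composing, we find that for every non-zero $v\in V^+$ there is a left $V$-linear map $\psi\colon V^+\to V$, homogeneous of negative degree, with $\psi(v)\ne0$.

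Let $\{g_j\}$ be a minimal homogeneous generating set of the right ideal $V^+$. Suppose there is a non-trivial homogeneous relation $\sum_jg_jv_j=0$ with $v_j\in V$, and take one of least degree. By minimality of the generators, all $v_j$ lie in $V^+$. Choose $\psi$ with $\psi(v_j)\ne0$ for some $j$. Then $\sum_jg_j\psi(v_j)=0$ is a non-trivial relation of smaller degree, a contradiction. Thus $V^+$ is a free right $V$-module on the $g_j$, so $V$ is the free associative algebra on them.
\end{proof}

The word ``generalized'' cannot be omitted. We construct a ring whose Koszul homology has just one non-trivial product, the square of a class of degree two. Its cubic equations are the entries of the product of an alternating matrix with the column of variables, as in the ideals of Huneke-Ulrich \cite{HU85}.

\begin{theorem}\label{counterexample}
Over every field $k$ of characteristic different from $2$ there is an Artinian local algebra $R$ of embedding dimension $4$ which is not Golod and satisfies
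\[
\syz_n^R(k)\simeq\bigoplus_{j=1}^7\syz_{n-j-1}^R(k)^{\oplus w_j}\quad\text{for all }n\ge9,
\]
where $(w_1,\dots,w_7)=(23,56,48,35,56,48,13)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the ring.} Let $Q=k[x_1,x_2,x_3,x_4]$, with indices read modulo $4$, and put
\[
g_a=x_a^2x_{a+2}-x_ax_{a+1}^2\qquad(a=1,\dots,4).
\]
With $m_a=x_a^2x_{a+2}x_{a+3}$, the products of these cubics with the variables are
\begin{equation}\label{products}
\begin{aligned}
x_ag_a&=\underline{x_a^3x_{a+2}}-x_a^2x_{a+1}^2,\\
x_{a+1}g_a&=x_a^2x_{a+1}x_{a+2}-\underline{x_ax_{a+1}^3},\\
x_{a+2}g_a&=x_a^2x_{a+2}^2-\underline{x_ax_{a+1}^2x_{a+2}},\\
x_{a+3}g_a&=m_a-m_{a+1}.
\end{aligned}
\end{equation}
Each underlined monomial occurs in only one of the sixteen products. Hence, up to scalars, $\sum_ax_{a+3}g_a=0$ is the only linear syzygy of the $g_a$.

Let $\varphi\colon Q_4\to k$ be the linear form with value $1$ on the monomials
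\[
x_1^2x_3^2,\qquad x_1x_2^2x_3,\qquad x_1x_3x_4^2
\]
and value $0$ on all other monomials. It vanishes on every product in \eqref{products}. So the ring
\[
R=Q/(g_1,\dots,g_4,\ \Ker\varphi,\ Q_5)
\]
has Hilbert series $1+4t+10t^2+16t^3+t^4$. Let $s\in R_4$ be the class of $x_1^2x_3^2$.

\emph{Step 2: Koszul homology.} Let $T_1,\dots,T_4$ be the exterior generators of $K$, with $\partial T_i=x_i$. Say that a class in $\rH_i(K)=\Tor^Q_i(R,k)$ has \emph{weight} $j$ if it is represented by a cycle with coefficients in $R_j$, that is, if its internal degree is $i+j$. The defining ideal has no elements of degree less than $3$, so $\rH_{\ge1}(K)$ lives in weights $2$, $3$ and $4$.

In weight $2$, Step 1 shows that $\rH_1$ has dimension $4$ and $\rH_2$ has dimension $1$. A single non-zero syzygy satisfies no relation over the domain $Q$, so $\rH_3$ and $\rH_4$ vanish in weight $2$.

For weight $4$, consider the elements
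\[
u_1=x_2^2x_3,\quad u_2=x_1x_2x_3,\quad u_3=x_1x_2^2,\quad u_4=x_1x_3x_4
\]
of $R_3$. They satisfy $x_ju_j=s$ and $x_iu_j=0$ for $i\ne j$. For a proper subset $L$ of $\{1,2,3,4\}$ and $j\notin L$, it follows that $sT_L=\partial(u_jT_jT_L)$, where $T_L=\prod_{i\in L}T_i$. Thus the weight $4$ part of $\rH(K)$ is spanned by the non-zero class of $sT_1T_2T_3T_4$.

The dimensions in weight $3$ can now be read off from
\[
(1-t)^4(1+4t+10t^2+16t^3+t^4)=1-4t^3-18t^4+56t^5-48t^6+12t^7+t^8.
\]
They are $19$, $56$, $48$, $12$ in homological degrees $1$, $2$, $3$, $4$.

\emph{Step 3: products.} The element $\sum_ix_{i+2}^2T_iT_{i+1}$ has boundary $\sum_ig_{i+1}T_i=0$, and its square is
\[
2(x_1^2x_3^2-x_2^2x_4^2)\,T_1T_2T_3T_4=2s\,T_1T_2T_3T_4.
\]
So its class $y\in\rH_2(K)$ satisfies $y^2\ne0$. The product on $\rH_{\ge1}(K)$ is trivial for a Golod ring, hence $R$ is not Golod.

Put $B=\rH(K)$. Let $V$ be the sum of the weight $2$ part of $B_1$ and the weight $3$ part of $B$. By Step 2,
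\[
B=k\oplus ky\oplus ky^2\oplus V,\qquad(\dim V_1,\dots,\dim V_4)=(23,56,48,12).
\]
A non-zero product of two homogeneous classes of positive degree has weight $4$, hence homological degree $4$, and both factors have weight $2$. It follows that $V\cdot B_{\ge1}=0$ and $y^3=0$.

By Kadeishvili's theorem \cite{Kad80}, $K$ is quasi-isomorphic to $B$ with a strictly unital $A_\infty$-structure extending its product. The $n$-ary operation has homological degree $n-2$ and can be chosen to preserve internal degrees. On classes of positive degree its value has weight at least $2n-(n-2)$, which exceeds $4$ for $n\ge3$. So all higher operations vanish, and $K$ is quasi-isomorphic to $B$ as an associative DG algebra. Their derived categories are therefore equivalent, with $K$ corresponding to $B$ and $k$ to $k$.

\emph{Step 4: the decomposition.} Let $P=B\oplus Bz$ be the DG $B$-module with $|z|=3$ and $\partial z=y$. The kernel of the augmentation $P\to k$ contains the DG submodule
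\[
W=V\oplus Vz\oplus ky^2z,
\]
which has zero differential and is annihilated by $B_{\ge1}$. The quotient of the kernel by $W$ has basis $y,y^2,z,yz$ and zero homology. Moreover $\dim_kW_j=w_j$ for $1\le j\le7$, and $W_j=0$ otherwise.

Passing to $K$ and restricting to $R$, we obtain an exact triangle
\[
P'\longrightarrow k\longrightarrow\bigoplus_{j=1}^7\Sigma^{j+1}k^{\oplus w_j}\longrightarrow\Sigma P'
\]
in the derived category of $R$, where $P'$ is the cone of a morphism $\Sigma^2K\to K$. In particular, $\Tor^R_n(k,P')=0$ for $n\geq 8$.

Lift the second map of the triangle to a morphism $f\colon F\to G$ of minimal free resolutions. For $n\ge9$ the map $f_n\otimes k$ is bijective, hence so is $f_n$. Comparing the cokernels of $F_{n+1}\to F_n$ and $G_{n+1}\to G_n$ gives the stated isomorphism.
\end{proof}

We end with two questions. The square of a Koszul cycle of degree two vanishes in characteristic $2$, so the construction above does not apply there.

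\begin{question}
Does the hypothesis of Theorem \ref{generalizedGolod} force $R$ to be Golod when $k$ has characteristic $2$?
\end{question}

We have not tried to optimize the constant in Theorem \ref{uniform}. Over a complete intersection, the following inequality is a consequence of Shamash's resolution.

\begin{question}
Let $M$ be a module of finite complexity over a local ring of codepth $c$. Is it true that
\[
\sum_{n\ge0}\beta_n(M)t^n\le\frac{\sum_i\rh_i(M)t^i}{(1-t^2)^c}\quad\text{for all real }t\in[0,1)\,?
\]
\end{question}

\end{document}
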